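\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\newcommand{\C}{\mathcal C}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\RR}{\mathbb R}
\numberwithin{equation}{section}

\begin{document}

\title[Weighted ending laminations of WP geodesics]{Weighted ending laminations and the Tits boundary of the Weil-Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinite Weil-Petersson (WP) geodesic rays in the Teichm\"uller space of every surface of finite type. A ray is determined up to bounded distance by the irrational part of its ending lamination and finitely many weights. The weights that occur with a given lamination form a polyhedral cone, and we determine which cones arise. This identifies the Tits boundary and gives a necessary and sufficient condition for two rays to be the ends of a bi-infinite geodesic.

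The main tool is a monotonicity theorem for WP geodesic segments, proved in \S\ref{sec:segments}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Weil-Petersson (WP) metric on the Teichm\"uller space $\Teich(S)$ is negatively curved and incomplete. Its completion is a $\CAT(0)$ space which is not locally compact and, except in low complexity, contains flats. One would like to label its geodesics by topological data, as Teichm\"uller geodesics are labelled by measured foliations. Brock, Masur and Minsky \cite{BMM} attached an {\it ending lamination} to each WP ray. They proved that it determines the ray from a given point when the ray is recurrent in the moduli space. They also reported examples of Brock in which distinct rays share a filling ending lamination. In this paper we find the missing invariant and classify all rays.

A ray of finite length is determined by its end points, so we consider only infinite rays. Two rays are {\it asymptotic} if they stay a bounded distance apart. An {\it irrational lamination} is a nonempty union of disjoint minimal laminations, none of which is a closed curve. Each component $\nu$ fills a subsurface $Y_\nu$. We write $\Lambda(r)$ for the ending lamination of a ray $r$ with its closed leaves removed. Let $\xi(S)=3g-3+b\geq1$ be the complexity of $S$, and let $\rho(S)=\lfloor(\xi(S)+1)/2\rfloor$. A {\it ratio cone} of dimension $k$ is a set
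\begin{equation}\label{eq:ratio}
K=\{w\in\RR^k:\ w_i\geq0,\ \ w_i\geq c_{ij}w_j\text{ for all }i\neq j\},\qquad c_{ij}\geq0,
\end{equation}
with nonempty interior.

\begin{thm}\label{thm:main}\textnormal{(Weighted ending lamination theorem)}
To each minimal irrational lamination $\nu$ is associated a ratio cone $K(\nu)$ of dimension $k(\nu)$, where $1\leq k(\nu)\leq\rho(Y_\nu)$. To each WP ray $r$ and each component $\nu$ of $\Lambda(r)$ is associated a nonzero weight $w_\nu(r)\in K(\nu)$. These have the following properties.
\begin{enumerate}
\item Two unit speed rays are asymptotic if and only if they have the same lamination $\Lambda$ and the same weights.
\item The unit speed rays from any point of $\Teich(S)$ correspond bijectively to the irrational laminations with nonzero weights $w_\nu\in K(\nu)$ satisfying $\sum_\nu|w_\nu|^2=1$.
\item The Euclidean cone over the Tits boundary is the union of the cones $\prod_{\nu\subset\Lambda}K(\nu)$, glued along common sublaminations, with the path metric.
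\end{enumerate}
\end{thm}

The cones and weights are canonical up to the order of the coordinates. For a weight in the interior of $K(\nu)$, the coordinates are the limiting speeds of the ray in $k(\nu)$ disjoint subsurfaces, which change as time passes (Proposition \ref{prop:speeds}).

The classification settles the visibility problem. For a sublamination $A\subset\Lambda(r)$ define the {\it energy} $E_r(A)=\sum_{\nu\subset A}|w_\nu(r)|^2$.

\begin{thm}\label{thm:vis}\textnormal{(Visibility)}
Two unit speed rays $r^+$ and $r^-$ are asymptotic to the two ends of a bi-infinite geodesic in $\Teich(S)$ if and only if both of the following hold.
\begin{enumerate}
\item $\Lambda(r^+)$ and $\Lambda(r^-)$ have no common component, and every curve crosses at least one of them.
\item $E_{r^+}(A)+E_{r^-}(B)<1$ whenever $A\subset\Lambda(r^+)$ and $B\subset\Lambda(r^-)$ are nonempty and disjoint sublaminations.
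\end{enumerate}
The geodesic is then unique.
\end{thm}

In particular, any two rays with distinct minimal filling laminations are joined by a geodesic. In general the weights matter. Let $Y^\pm$ be disjoint one holed tori in a closed surface of genus three, and let $\Lambda(r^\pm)$ have two components, filling $Y^\pm$ and $S\setminus Y^\pm$. The rays are joined exactly when their energies in $Y^+$ and $Y^-$ add up to less than $1$.

The class of cones in Theorem \ref{thm:main} cannot be made smaller.

\begin{thm}\label{thm:real}\textnormal{(Prescribed cones)}
Let $K$ be a ratio cone of dimension $k\geq2$. Suppose that $S$ has genus at least $k$ and is not the closed surface of genus two. Then $K=K(\lambda)$ for some minimal filling lamination $\lambda$ on $S$.
\end{thm}

When $k(\lambda)=1$ the lamination alone determines the ray from a given point. This holds for laminations of recurrent rays by \cite{BMM}. We add a combinatorial criterion, which involves no condition on twisting.

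\begin{cor}\label{cor:unique}\textnormal{(Uniqueness)}
Let $\lambda$ be minimal and filling, and let $(p_n)$ be a hierarchy path in the pants graph from $p_0$ to $\lambda$. Then $k(\lambda)=1$ in each of the following cases.
\begin{enumerate}
\item For some $A$, no two disjoint non-annular subsurfaces both have coefficient $d_Y(p_0,\lambda)>A$.
\item $\limsup_n d_S(p_0,p_n)/\log n=\infty$.
\end{enumerate}
\end{cor}

Brock and Masur \cite{BrM} described the boundary in terms of laminations when $\xi(S)\leq3$. There one number per component suffices. Modami \cite{Mo1} constructed rays with prescribed laminations and controlled those with {\it narrow} end invariant, a special case of condition (1) of the corollary. In \cite{Mo2} he proved that a narrow lamination with bounded annular coefficients determines the ray. Visibility was known when one of the rays is recurrent \cite{BMM}, and for rays asymptotic to the thick parts of certain strata \cite{MiM}. These results also show that the distance between the rays tends to zero, which we do not address. Nor do we describe the cone topology on the boundary, or give a formula for the numbers $c_{ij}$ of a general lamination.

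The idea of the proof is to order the rays, declaring $r\leq r'$ when $r$ is behind $r'$ in every subsurface. We show that the rays with a given lamination form a distributive lattice, and the weights are the homogeneous homomorphisms from this lattice to $[0,\infty)$. The main step is to show that contraction along geodesics toward a base point almost preserves the order. An error $o(R)$ at scale $R$ would not be enough, because the errors must be summed over all scales. We obtain the error $O(R^{1-\epsilon})$.

Several ideas come from elsewhere. We use the cubical models of Behrstock, Hagen and Sisto \cite{BHS3}. Exchanging two minimizers for their minimum and maximum is the basic device of Aubry--Mather theory \cite{Ban}. Fern\'os, Futer and Hagen \cite{FFH} study convex subsets of the Tits boundary of a cube complex which are analogous to our sets of rays with a fixed lamination. The energy inequality in Theorem \ref{thm:vis} is a strict form of the Owen--Provan condition for geodesics in tree space \cite{OP}.

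\subsection{Outline of the paper}
Sections \ref{sec:wp} and \ref{sec:cc} contain background. Section \ref{sec:segments} proves the monotonicity theorem. In Section \ref{sec:lam} we split a ray according to the components of its lamination. Theorem \ref{thm:main} and Corollary \ref{cor:unique} are proved in Section \ref{sec:weights}, Theorem \ref{thm:vis} in Section \ref{sec:vis}, and Theorem \ref{thm:real} in Section \ref{sec:real}.

\section{The Weil-Petersson completion and its rays}\label{sec:wp}

We refer to \cite{Mas,DW,W1,W2} for the WP metric and to \cite{BH} for $\CAT(0)$ spaces.

\medskip\noindent{\bf Strata and length-functions:}
Let $X=X(S)$ be the completion of $\Teich(S)$. For a multi-curve $\sigma$, the closed stratum $X_\sigma$ is the set where the curves of $\sigma$ have length zero. It is convex. It is isometric to the product of the spaces $X(Y)$ over the components $Y$ of $S\setminus\sigma$ other than pairs of pants. By non-refraction, the curves pinched at an interior point of a geodesic segment are those pinched at both of its ends. Lengths of measured laminations are strictly convex along geodesics in $\Teich(S)$, and $d(x,X_\alpha)\leq(2\pi\ell_\alpha(x))^{1/2}$ for each curve $\alpha$.

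\medskip\noindent{\bf Contraction:}
Fix $x_0\in\Teich(S)$ and put $|x|=d(x_0,x)$. For $t\in[0,1]$ let $tx$ be the point of $[x_0,x]$ at distance $t|x|$ from $x_0$. The map $x\mapsto tx$ is $t$-Lipschitz, and for all $p\in X$,
\begin{equation}\label{eq:CN}
(1-t)|p|^2+t\,d(p,x)^2\geq t(1-t)|x|^2+d(p,tx)^2 .
\end{equation}

\noindent{\bf Rays:}
Let $\R$ be the set of rays $r:[0,\infty)\to X$ from $x_0$ with constant speed $|r|\geq0$. Every ray in $X$ is asymptotic to exactly one of these, and we identify the two. With the metric $d(r,r')=\lim d(r(t),r'(t))/t$, the space $\R$ is the Euclidean cone over the Tits boundary. It is a complete $\CAT(0)$ space. Rays are rescaled by $(sr)(t)=r(st)$.

An {\it ending measure} of $r$ is a projective limit of distinct Bers curves along $r$. The ending lamination of \cite{BMM} is the union of the supports of the ending measures and the curves whose lengths tend to zero. Thus the components of $\Lambda(r)$ are the minimal components of ending measures which are not closed curves. We put $\Lambda(0)=\emptyset$.

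\begin{thm}\label{thm:CL}\cite[Theorem 1.1]{CL}
Suppose that a nested family of nonempty closed convex subsets of $X$ has empty intersection. Then the intersection of their boundaries at infinity is nonempty and has intrinsic radius at most $\pi/2$.
\end{thm}

Caprace and Lytchak prove this for complete $\CAT(0)$ spaces in whose asymptotic cones the compact sets have bounded dimension. For $X$ this bound is due to Behrstock and Minsky \cite{BeM}.

\section{Subsurface coefficients and cubical models}\label{sec:cc}

In this section and the next, all constants depend only on $S$. We write $\xi=\xi(S)$ and $\rho=\rho(S)$.

A {\it domain} is a connected essential subsurface of complexity at least one, possibly $S$ itself. At most $\rho$ domains are pairwise disjoint. A multi-curve {\it cuts} $Y$ if it cannot be isotoped off $Y$. Projecting a Bers pants decomposition gives a map $\pi_Y$ from $X$ to the curve graph $\C(Y)$. We write $d_Y(x,y)$ for the distance between $\pi_Y(x)$ and $\pi_Y(y)$, and $[x,y]_Y$ for a geodesic between them. The following facts are standard \cite{MM1,MM2,Br,Beh,BKMM,BHS2}. In them $M$ is a large constant.

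\begin{enumerate}
\item[(H1)] The graphs $\C(Y)$ are uniformly hyperbolic and the maps $\pi_Y$ are uniformly coarsely Lipschitz.
\item[(H2)] (Distance formula) For each threshold at least $M$, the sum of the $d_Y(x,y)$ exceeding it equals $d(x,y)$, up to multiplicative and additive constants depending on the threshold.
\item[(H3)] (Behrstock inequality and bounded geodesic image) If $d_Y(x,y)>M$ and $\partial Y$ cuts $Z$, then $\pi_Z(\partial Y)$ is within $M$ of $[x,y]_Z$. If moreover $Y\subset Z$, some vertex of $[x,y]_Z$ does not cut $Y$.
\item[(H4)] (Product regions) If $\sigma$ cuts $V$, then $\pi_V(X_\sigma)$ is within $M$ of $\pi_V(\sigma)$. Otherwise $V$ lies in a component $Y$ of $S\setminus\sigma$, and on $X_\sigma$ the map $\pi_V$ agrees, up to $M$, with the projection from the factor $X(Y)$. Each $x\in X$ has a {\it gate} $x_\sigma\in X_\sigma$ with $d_V(x,x_\sigma)\leq M$ for all $V$ not cut by $\sigma$.
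\item[(H5)] (Median) There is a coarsely Lipschitz map $m:X^3\to X$ such that $\pi_Y(m(x,y,z))$ is within $M$ of each of $[x,y]_Y$, $[y,z]_Y$ and $[x,z]_Y$.
\end{enumerate}

The Gromov boundary of $\C(Y)$ is the space $\EL(Y)$ of minimal filling laminations, and convergence to it is coarse Hausdorff convergence \cite{Kla,Ham}. This has the following standard consequence.
\begin{enumerate}
\item[(H6)] If curves $\gamma_n$ converge projectively to a measured lamination with a component $\nu\in\EL(Y)$, then $\pi_Y(\gamma_n)\to\nu$.
\end{enumerate}

We say that $z$ is {\it between} $x$ and $y$ if $d(z,m(x,y,z))=O(1)$. Equivalently, $\pi_Y(z)$ is within $O(1)$ of $[x,y]_Y$ for all $Y$.

\begin{lem}\label{lem:basic}\hfill
\begin{enumerate}
\item If $N\geq1$ and $d_Y(x,y)\leq N$ for all $Y$, then $d(x,y)=O(N^\xi)$.
\item If $d_Y(x,y)>M$, then $d(x,X_{\partial Y})=O(1+d(x,y))$.
\item If $z$ is between $x$ and $y$, and $d_Y(x,z)$ and $d_Y(z,y)$ exceed $M$, then $d(z,X_{\partial Y})=O(1)$.
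\end{enumerate}
\end{lem}

\begin{proof}
(1) By (H3), the domains $Y\subsetneq Z$ with $d_Y(x,y)>M$ lie in $O(N)$ proper subdomains of $Z$. By induction on complexity, $O(N^{\xi-1})$ domains contribute to the distance formula.

(2), (3) Let $\partial Y$ cut $V$. In case (2), (H3) gives $d_V(x,\partial Y)\leq d_V(x,y)+M$. In case (3), $\pi_V(\partial Y)$ is close to both $[x,z]_V$ and $[z,y]_V$, and hence to $\pi_V(z)$. Now apply (H2) to the point and its gate.
\end{proof}

An {\it ideal} of a finite poset is a downward closed subset. The median of three ideals consists of the elements lying in at least two of them.

\begin{thm}\label{thm:model}\textnormal{(Cubical model)} \cite[\S2]{BHS3}
For $x,y\in X$ there are a finite poset $P$, with no antichain of more than $\rho$ elements, and a map $\Phi$ from the ideals of $P$ to $X$, with the following properties.
\begin{enumerate}
\item $\Phi(\emptyset)=x$ and $\Phi(P)=y$.
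\item $d(\Phi(A),\Phi(B))$ equals the cardinality $|A\triangle B|$, up to uniform multiplicative and additive constants.
\item $\Phi$ preserves medians up to $O(1)$, and every point between $x$ and $y$ is within $O(1)$ of its image.
\end{enumerate}
\end{thm}

The theorem of \cite{BHS3} provides a quasimedian quasi-isometry from a $\CAT(0)$ cube complex of dimension at most $\rho$ to the hull of $\{x,y\}$. To get the form above, take vertices mapping near $x$ and $y$, and let $P$ be the set of hyperplanes separating them. The ideals are then the vertices of the interval between the two.

We call $(P,\Phi)$ the {\it model of $(x,y)$}. The maximal elements of an ideal form an antichain. Therefore
\begin{equation}\label{eq:breadth}
\text{any union of ideals is the union of at most $\rho$ of them.}
\end{equation}

\section{Monotonicity of Weil-Petersson geodesic segments}\label{sec:segments}

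\subsection{The distance from a geodesic to the model}
Put $\theta=1/(\xi+1)$.

\begin{prop}\label{prop:hull}
If $z\in[x,y]$ and $R\geq1+d(x,y)$, then $d(z,m(x,y,z))=O(R^{1-\theta})$.
\end{prop}

\begin{proof}
Let $z'=m(x,y,z)$ and $N=\lceil R^\theta\rceil$.

\begin{claim}
For each domain $Y$ there is a point $z_Y$ with $d(z,z_Y)=O(R/N)$ and $d_Y(z_Y,z')=O(N)$.
\end{claim}

Fix a large constant $L$. If $d_Y(z,z')\leq2NL$, take $z_Y=z$. Otherwise parametrize $G=[z',z]_Y$ by arc-length, and let $h(p)$ be the parameter of a point of $G$ nearest to $\pi_Y(p)$. The function $h$ is coarsely Lipschitz, and it is bounded at $x$ and at $y$. So there are points $u_0,\dots,u_N$ in order along $[x,z]$, and $v_0,\dots,v_N$ in order along $[y,z]$, such that $h(u_i)$ and $h(v_i)$ equal $2iL+O(1)$. The error does not depend on $L$. For some $i$,
$$d(u_{i-1},u_i)+d(v_{i-1},v_i)\leq R/N.$$
Let $\alpha=G((2i-1)L)$, choose $p\in X_{\partial Y\cup\alpha}$, and put
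$$u=m(u_{i-1},u_i,p),\qquad v=m(v_{i-1},v_i,p).$$
Both $\pi_Y(u)$ and $\pi_Y(v)$ are close to $\alpha$. By Lemma \ref{lem:basic}(3), both points are within $O(1)$ of $X_{\partial Y}$.

Suppose that $V\subsetneq Y$ and $d_V(u,v)>M$. By (H3), $\partial V$ is close to $\alpha$ in $\C(Y)$. For $j=i-1,i$ the geodesic $[u_j,v_j]_Y$ stays at distance at least $L-O(1)$ from $\alpha$. So $d_V(u_j,v_j)\leq M$, again by (H3), and it follows that $d_V(u,v)=O(1)$. Thus $d_V(u,v)$ is bounded for all $V\subseteq Y$, and the $X(Y)$-coordinates of the gates of $u$ and $v$ are close.

Hence $u$ and $v$ are within $O(1)$ of one fiber $W$ of the projection $X_{\partial Y}\to X(Y)$. The points $u_i$ and $v_i$ are within $O(R/N)$ of $W$. Since $W$ is convex and $z\in[u_i,v_i]$, so is $z$. Let $z_Y$ be the point of $W$ nearest to $z$. Its projection to $\C(Y)$ is close to $\alpha$, which proves the claim.

\medskip
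In the model of $(z,z')$ choose ideals $A_Y$ with $\Phi(A_Y)$ close to $m(z,z',z_Y)$. Then $|A_Y|=O(R/N)$ and $d_Y(\Phi(A_Y),z')=O(N)$. Let $A$ be the union of all the $A_Y$. By \eqref{eq:breadth}, $|A|=O(R/N)$. The point $\Phi(A)$ is between $\Phi(A_Y)$ and $z'$, so $d_Y(\Phi(A),z')=O(N)$ for every $Y$. Lemma \ref{lem:basic}(1) now gives $d(z,z')=O(R/N+N^\xi)=O(R^{1-\theta})$.
\end{proof}

\subsection{Boxes}
Fix a model. We write $d(A,B)$ and $d_Y(A,B)$ for distances between $\Phi(A)$ and $\Phi(B)$. For any two ideals, the images of $A\cap B$, $A$, $A\cup B$ and $B$ form a {\it rectangle}: each is between its two neighbors. Approximating four points by a tree shows that, in each $\C(Y)$, one pair of opposite sides of a rectangle has bounded length. So opposite sides have the same coefficients up to $O(1)$. By (H2), three vertices also determine the fourth up to $O(1)$.

A {\it block} is a set $U=B\setminus A$, where $A\subset B$ are ideals. It has a smallest presentation $B_0\setminus A_0$, in which $B_0$ is the ideal generated by $U$. Since $A\cap B_0=A_0$ and $A\cup B_0=B$, the two presentations are opposite sides of a rectangle. Put
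$$\|U\|=d(A_0,B_0),\qquad\supp U=\{Y:\ d_Y(A_0,B_0)>M_1\},$$
where $M_1$ is a large constant. Two blocks are {\it independent} if every domain in the support of one is disjoint from every domain in the support of the other.

\begin{lem}\label{lem:box}\textnormal{(Boxes)}
\begin{enumerate}
\item If no element of a block $U$ is comparable to an element of a block $V$, then $U$ and $V$ are independent. This applies when $U\subset A\setminus B$ and $V\subset B\setminus A$ for ideals $A$ and $B$.
\item Let $A,U_1,\dots,U_k$ be disjoint sets such that $A$ and each $A\cup U_i$ are ideals. There are a multi-curve $\sigma$, a grouping $X_\sigma=X_1\times\dots\times X_k$ of the factors, and points $a_i,b_i\in X_i$, with the following property. For every $I$, the point $\Phi(A\cup\bigcup_{i\in I}U_i)$ is within $O(1)$ of the point whose coordinates are $b_i$ for $i\in I$ and $a_i$ for $i\notin I$.
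\item If $A\subset B$, then $d(A,B)=\|B\setminus A\|+O(1)$.
\item If $A\subset B\subset C$ and the blocks $B\setminus A$ and $C\setminus B$ are independent, then $d(A,C)=(d(A,B)^2+d(B,C)^2)^{1/2}+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Remove $U\cup V$ from the ideal it generates. What remains is an ideal $D$, and $D\cup U$ and $D\cup V$ are ideals as well. Consider the resulting rectangle, and let $Y\in\supp U$ and $Z\in\supp V$. In $\C(Z)$ the two sides presenting $U$ are short and far apart. So $Y\neq Z$. If $\partial Y$ cut $Z$, then by (H3) its projection would be close to both of these sides, which is impossible. By symmetry $\partial Z$ does not cut $Y$. Hence $Y$ and $Z$ are disjoint.

For the other parts, consider points $y_0,\dots,y_k$ and a constant $M_2\geq M$. Put $\mathcal Y_i=\{Y:d_Y(y_0,y_i)>M_2\}$, and suppose that domains from different families are disjoint. The subsurfaces $F_i$ filled by the families $\mathcal Y_i$ are then disjoint. They may be empty or disconnected. Let $\sigma$ be the union of their boundaries.

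A domain $V$ cut by $\sigma$ belongs to no family, and it is cut by $\partial Y$ for some $Y$ in some family. By (H3), all the $\pi_V(y_i)$ are close to $\pi_V(\partial Y)$, and hence to $\pi_V(\sigma)$. So every $y_i$ is close to its gate in $X_\sigma$. The gates of $y_0$ and $y_i$ are close in all factors other than the components of $F_i$. Let $X_i$ be the product of the factors in $F_i$, and add any remaining factors to $X_1$. Up to $O(1)$, the point $y_i$ differs from $y_0$ only in $X_i$.

This proves (4), with $y_0=\Phi(B)$. Together with (1), it proves (2) when $|I|\leq1$. By (H4) the two dimensional faces of a box in $X_1\times\dots\times X_k$ are rectangles. At most $\rho$ of the $U_i$ are nonempty, and three vertices determine the fourth, so (2) follows by induction on $|I|$. Part (3) is the case $k=2$ of (2), applied to the rectangle formed by two presentations.
\end{proof}

\subsection{The exchange inequality}
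Let $R\geq1+|P|$. Given ideals $A\subset A'$ and $n\geq1$, divide the geodesic from $\Phi(A)$ to $\Phi(A')$ into $n$ equal parts. By Proposition \ref{prop:hull}, the $j$th division point is within $O(R^{1-\theta})$ of the image of an ideal $D_j$ with $A\subset D_j\subset A'$. We take $D_0=A$ and $D_n=A'$. The same proposition, applied to initial subsegments, gives $|D_i\setminus D_j|=O(R^{1-\theta})$ for $i<j$. Put $A_j=\bigcup_{i\leq j}D_i$. By \eqref{eq:breadth} we obtain a {\it chain}
\begin{equation}\label{eq:chain}
A=A_0\subset\dots\subset A_n=A',\qquad d(A_{j-1},A_j)\leq\frac{d(A,A')}n+O(R^{1-\theta}).
\end{equation}

\begin{lem}\label{lem:obtuse}\textnormal{(Obtuse angles)}
If $A\subset B\subset A'$, then
$$\big(d(A,B)^2+d(B,A')^2\big)^{1/2}\leq d(A,A')+O(R^{1-\theta/2}).$$
\end{lem}

\begin{proof}
Take a chain with $n=\lceil R^{\theta/2}\rceil$. Split $A_j\setminus A_{j-1}$ into its part $U_j$ inside $B$ and its part $V_j$ outside $B$. If $i<j$, then $V_i\subset A_i\setminus B$ and $U_j\subset B\setminus A_i$, so $V_i$ and $U_j$ are independent.

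Let $F_j$ be the subsurface filled by the supports of $V_1,\dots,V_j$. The support of $U_j$ is disjoint from $F_{j-1}$. The subsurfaces $F_j$ increase, so $F_j=F_{j-1}$ for all but at most $\xi$ indices. When $F_j=F_{j-1}$, the blocks $U_j$ and $V_j$ are independent, and Lemma \ref{lem:box} gives
$$(\|U_j\|^2+\|V_j\|^2)^{1/2}=d(A_{j-1},A_j)+O(1).$$
For the exceptional indices the left side is $O(R/n)$.

The chains $A_j\cap B$ and $A_j\cup B$ show that $d(A,B)\leq\sum\|U_j\|+O(n)$ and $d(B,A')\leq\sum\|V_j\|+O(n)$. The triangle inequality in $\RR^2$ now gives the lemma, with error $O(nR^{1-\theta}+R/n)$.
\end{proof}

\begin{lem}\label{lem:exchange}\textnormal{(Exchange)}
If $A\subset A'$ and $B\subset B'$, then
$$d(A\cap B,A'\cap B')^2+d(A\cup B,A'\cup B')^2\leq d(A,A')^2+d(B,B')^2+O(R^{2-\theta/6}).$$
\end{lem}

\begin{proof}
Take chains $(A_j)$ and $(B_j)$ with $n=\lceil R^{\theta/3}\rceil$, and extend them to be constant for $j\leq0$ and for $j\geq n$. Let $U_j=A_j\setminus A_{j-1}$ and $V_j=B_j\setminus B_{j-1}$. The sets $U_i\cap V_j$ are pairwise disjoint. So for some integer $s\in[0,\sqrt n]$,
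$$\sum_j|U_j\cap V_{j+s}|=O(R/\sqrt n).$$
Shift the indices of the second chain by $s$, and put $E_j=U_j\cap V_j$. At most $n+s$ steps are now nontrivial. Define
\begin{align*}
U_j^-&=U_j\cap B_{j-1}, & U_j^+&=U_j\setminus B_j,\\
V_j^-&=V_j\cap A_{j-1}, & V_j^+&=V_j\setminus A_j.
\end{align*}
At step $j$, the intersection of the two chains gains $U_j^-$, $V_j^-$ and then $E_j$. Their union gains $E_j$ and then $U_j^+$, $V_j^+$. By Lemma \ref{lem:box}(1), $U_j^-$ and $V_j^-$ are independent, and so are $U_j^+$ and $V_j^+$.

Let $a_j$ and $b_j$ be the distances moved at this step by the intersection and by the union. Lemmas \ref{lem:box} and \ref{lem:obtuse} give
\begin{align*}
(a_j^2+b_j^2)^{1/2}&\leq\big(\|U_j^-\|^2+\|V_j^-\|^2+\|U_j^+\|^2+\|V_j^+\|^2\big)^{1/2}+O(1+|E_j|)\\
&\leq\big(\|U_j\|^2+\|V_j\|^2\big)^{1/2}+O(R^{1-\theta/2}+|E_j|)\\
&\leq\tfrac1n\big(d(A,A')^2+d(B,B')^2\big)^{1/2}+O(R^{1-\theta/2}+|E_j|).
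\end{align*}
Sum over the $n+s$ steps. The total error is $O(nR^{1-\theta/2}+R/\sqrt n)=O(R^{1-\theta/6})$. Apply the triangle inequality in $\RR^2$ and square.
\end{proof}

\subsection{Contraction preserves the order}
Write $x\preceq y$ if $d(x,m(x_0,x,y))\leq\kappa$. We take the constant $\kappa$ so large that $m(x_0,x,y)\preceq y$ always holds, and that $A\subset B$ implies $\Phi(A)\preceq\Phi(B)$ in every model starting at $x_0$. Put
$$\Delta(x,y)=\inf\{d(x,x')+d(y,y'):\ x'\preceq y'\}.$$
Since $m$ is coarsely Lipschitz, $\Delta(x,y)$ equals $d(x,m(x_0,x,y))$ up to multiplicative and additive constants. Let $\epsilon=\theta/12$.

\begin{thm}\label{thm:mono}\textnormal{(Monotonicity)}
For all $x,y\in X$ and $t\in(0,1]$,
\begin{enumerate}
\item $\Delta(tx,ty)\leq t\Delta(x,y)+O\big((1+t|x|+t|y|)^{1-\epsilon}\big)$;
\item $\Delta(ty,y)=O\big((1+t|y|)^{1-\epsilon}\big)$.
\end{enumerate}
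\end{thm}

\begin{proof}
(1) Suppose first that $x\preceq y$. Work in the model of $(x_0,y)$, with $R$ comparable to $1+|y|$. Let $\Phi(A)$ be close to $x$. By Proposition \ref{prop:hull} there are ideals $B\subset A$ and $B'$ whose images are within $O(R^{1-\theta})$ of $tx$ and $ty$. Put $p=\Phi(B\cap B')$ and $q=\Phi(B\cup B')$.

Apply Lemma \ref{lem:exchange} to the pairs $\emptyset\subset B$ and $\emptyset\subset B'$, and to the pairs $B\subset A$ and $B'\subset P$. Adding the results with weights $1-t$ and $t$ gives
$$(1-t)(|p|^2+|q|^2)+t\big(d(p,x)^2+d(q,y)^2\big)\leq t(1-t)(|x|^2+|y|^2)+O(R^{2-2\epsilon}).$$
By \eqref{eq:CN}, $d(p,tx)^2+d(q,ty)^2=O(R^{2-2\epsilon})$. Since $p\preceq q$, we get $\Delta(tx,ty)=O(R^{1-\epsilon})$.

For general $x$ and $y$, apply this to a pair $x'\preceq y'$ which nearly realizes $\Delta(x,y)\leq|x|$. As contraction is $t$-Lipschitz,
$$\Delta(tx,ty)\leq t\Delta(x,y)+O\big((1+|x|+|y|)^{1-\epsilon}\big).$$
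To reduce the error, contract first by a factor in $(\frac12,1]$ and then repeatedly by $\frac12$. The error made $i$ steps before the last is afterwards multiplied by $2^{-i}$. So the total error is at most a constant times
$$\sum_{i\geq0}2^{-i}\big(1+2^{i+1}t(|x|+|y|)\big)^{1-\epsilon}=O\big((1+t|x|+t|y|)^{1-\epsilon}\big).$$

(2) Let $H=\{u:u\preceq y\}$. If $u\in H$, every point between $x_0$ and $u$ is within $O(1)$ of $H$. Proposition \ref{prop:hull} therefore gives
$$d(tv,H)\leq t\,d(v,H)+O\big((1+|v|)^{1-\epsilon}\big)$$
for all $v\in X$. Iterate as in (1), starting from $v=y$.
\end{proof}

\section{Ending laminations of rays}\label{sec:lam}

From now on, constants may also depend on the rays under discussion.

\begin{lem}\label{lem:stratum}
If $\pi_Y$ is unbounded along $r\in\R$, then $r$ stays a bounded distance from $X_{\partial Y}$.
\end{lem}

\begin{proof}
There are arbitrarily large $t$, and $T>t$, such that $d_Y(x_0,r(t))$ and $d_Y(r(t),r(T))$ exceed $2M$. By Theorem \ref{thm:mono}(2), the point $z=m(x_0,r(t),r(T))$ is within $O(t^{1-\epsilon})$ of $r(t)$. If $d_Y(z,r(t))>M$, apply Lemma \ref{lem:basic}(2). Otherwise apply Lemma \ref{lem:basic}(3) to $z$. In both cases $d(r(t),X_{\partial Y})=O(t^{1-\epsilon})$. This distance is a convex function of $t$, so it is bounded.
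\end{proof}

\begin{prop}\label{prop:split}\textnormal{(Splitting of rays)}
Let $r\in\R$ be nonzero.
\begin{enumerate}
\item $\Lambda(r)$ is nonempty. If $\nu$ is one of its components, then $\pi_{Y_\nu}(r(t))\to\nu$. The projection of $r$ to any other domain is bounded.
\item Let $\sigma=\bigcup_\nu\partial Y_\nu$. Then $r$ is asymptotic to a ray in $X_\sigma$ whose coordinate in $X(Y_\nu)$ is a nonconstant ray $r_\nu$ with lamination $\nu$, and whose other coordinates are constant.
\end{enumerate}
Moreover, every $\lambda\in\EL(S)$ is the lamination of some ray.
\end{prop}

\begin{proof}
Suppose first that $r$ does not stay a bounded distance from any $X_\alpha$. Then the length of every curve tends to infinity along $r$. Let $\gamma_n$ be Bers curves at times $t_n\to\infty$, and let $\mu$ be a limit of $\gamma_n/\ell_{\gamma_n}(x_0)$. By convexity $\ell_\mu\leq1$ along $r$, so $\mu$ has no closed leaf. By (H6) and Lemma \ref{lem:stratum}, no component of $\mu$ fills a proper domain. So the support of $\mu$ is some $\lambda\in\EL(S)$. By the collar lemma, $\mu$ has bounded intersection number with all Bers curves along $r$. Every ending measure therefore has zero intersection with $\mu$ and is supported on $\lambda$. Hence $\pi_S(r(t))\to\lambda$. By Lemma \ref{lem:stratum} the other projections are bounded.

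In general, let $\sigma'$ be a maximal multi-curve such that $r$ stays a bounded distance from $X_{\sigma'}$. Then $r$ is asymptotic to a ray in $X_{\sigma'}=\prod X(Y)$. By maximality, the previous paragraph applies to each coordinate. So for each factor, $\pi_Y(r(t))$ converges to some $\nu\in\EL(Y)$, and by (H4) the other projections are bounded. To prove (1) and (2), it remains to identify these laminations $\nu$ with the components of $\Lambda(r)$.

By (H6), each component of $\Lambda(r)$ is one of them. For the converse it suffices to find, at arbitrarily late times, Bers curves which are vertices of $\C(Y)$. Suppose that there are none. Very short curves belong to every Bers pants decomposition, so the curves inside $Y$ have lengths bounded below along $r$. The lengths of the curves in $\partial Y$ are non-increasing, because $r$ is a limit of segments ending in $X_{\partial Y}$. They do not all tend to zero, for otherwise Bers pants decompositions would eventually contain $\partial Y$, and so a curve inside $Y$. Thus $\ell_\gamma(r(t))\to c>0$ for some $\gamma\subset\partial Y$.

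By Wolpert's geodesic limit theorem (\cite{W1}, see \cite[\S4]{Mo1}), there are $s>0$ and mapping classes $\psi_n$ such that a subsequence of the segments $\psi_nr|_{[n,n+s]}$ converges to a geodesic $\zeta$. Let $\tau$ be the multi-curve pinched in the interior of $\zeta$. By the length bounds we may assume that $\psi_n\gamma$ is a fixed curve, which lies together with $\psi_nY$ in one component $V$ of $S\setminus\tau$. This curve has constant length $c$ along $\zeta$. By strict convexity, the $X(V)$-coordinate of $\zeta$ is constant.

Let $b$ be the Busemann function of the coordinate ray $r_\nu$. It is convex along $r$ with limiting slope $-|r_\nu|$, so it drops by at least $s|r_\nu|$ on each $[n,n+s]$. But on $X_\tau$ the $1$-Lipschitz function $b\circ\psi_n^{-1}$ depends only on the $X(V)$-coordinate, so it is constant along $\zeta$. This is a contradiction.

For the last statement (compare \cite[\S8]{Mo1}), let $\mu$ be a transverse measure on $\lambda$. The sets $\{\ell_\mu\leq c\}$ with $c>0$ are nonempty, closed and convex in $X$, and their intersection is empty. By Theorem \ref{thm:CL}, $\ell_\mu$ is bounded along some ray. As in the first paragraph, every ending measure of this ray is supported on $\lambda$.
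\end{proof}

For an irrational lamination $\Lambda$, let $\R(\Lambda)=\{r\in\R:\Lambda(r)\subset\Lambda\}$. The proposition gives an isometry
\begin{equation}\label{eq:product}
\R(\Lambda)=\prod_{\nu\subset\Lambda}\R(\nu),\qquad r\mapsto(r_\nu),
\end{equation}
where $r_\nu=0$ if $\nu$ is not a component of $\Lambda(r)$. Each factor $\R(\nu)$ may be computed in $X(Y_\nu)$. With (H4), the proposition also shows that
\begin{equation}\label{eq:cross}
d(r(t),X_\alpha)\text{ is bounded}\iff\alpha\text{ does not cross }\Lambda(r).
\end{equation}

\section{Weights}\label{sec:weights}

\subsection{Meets and joins of rays}
Let $\X$ be the set of maps $u:[1,\infty)\to X$ with $|u(t)|=O(t)$, where two maps are identified if their distance is $o(t)$. Give it the metric $\limsup d(u(t),v(t))/t$. It contains $\R$ isometrically.

The median identities hold in trees, so by (H1) and (H2) they hold in $X$ up to $O(1)$. Thus $m$ makes $\X$ a median algebra with a Lipschitz median. We use the following facts, which hold in any median algebra with a base point $0$.
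\begin{itemize}
\item The element $u\wedge v=m(0,u,v)$ is the greatest lower bound for the order in which $u\leq v$ means $u=u\wedge v$.
\item The elements below a given $u$ form a distributive lattice, with join $v\vee v'=m(v,v',u)$.
\item The map $v\mapsto u\wedge v$ preserves medians.
\item The interval $I(u,v)=\{z:m(u,v,z)=z\}$ contains $u\wedge v$, and contains $u\vee v$ if it exists. When $u\leq v$ it equals $\{z:u\leq z\leq v\}$.
\end{itemize}
In $\X$ we have $u\leq v$ if and only if $\Delta(u(t),v(t))=o(t)$. In that case Lemma \ref{lem:obtuse} gives
\begin{equation}\label{eq:obtuse}
|u(t)|^2+d(u(t),v(t))^2\leq|v(t)|^2+o(t^2).
\end{equation}

\begin{thm}\label{thm:lattice}
Let $r,r'\in\R$. Then $r\wedge r'\in\R$. If $r$ and $r'$ have an upper bound in $\X$, then $r\vee r'\in\R$.
\end{thm}

\begin{proof}
Let $z(t)$ represent $r\wedge r'$, and put $z_T(t)=\frac tTz(T)$ for $t\leq T$. Choose any function $T(t)\geq t$, and let $u(t)=z_{T(t)}(t)$. By Theorem \ref{thm:mono}(1),
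$$\Delta(u(t),r(t))\leq\tfrac tT\Delta(z(T),r(T))+O(t^{1-\epsilon})=o(t).$$
So $u\leq r$. Likewise $u\leq r'$, and hence $u\leq z$.

Put $N(t)=|z(t)|^2/t^2$. Since the function $T(t)$ was arbitrary, \eqref{eq:obtuse} shows that
$$d(z_T(t),z(t))^2/t^2\leq N(t)-N(T)+o(1)$$
as $t\to\infty$, uniformly in $T\geq t$. The left side is non-negative and $N$ is bounded, so $N$ converges. The left side therefore tends to zero uniformly. For fixed $s\leq t$ we have $d(z_T(s),z_t(s))\leq\frac std(z_T(t),z(t))$. Hence the segments $z_T$ converge to a ray $z_\infty$, and $d(z_\infty(t),z(t))=o(t)$.

For $z=r\vee r'$ the same argument gives $u\geq z$. The rest of the proof is unchanged, with $N(T)-N(t)$ in place of $N(t)-N(T)$.
\end{proof}

\begin{lem}\label{lem:comp}
Let $q,r,r'\in\R$.
\begin{enumerate}
\item If $q\in I(r,r')$, each component of $\Lambda(q)$ is a component of $\Lambda(r)$ or of $\Lambda(r')$. This applies to every $q$ on the geodesic from $r$ to $r'$ in $\R$.
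\item If $r_n\to q$ in $\R$, then $\Lambda(q)\subset\Lambda(r_n)$ for large $n$.
\end{enumerate}
In particular, $\R(\Lambda)$ is closed and convex.
\end{lem}

\begin{proof}
Let $\nu\in\EL(Y)$ be a component of $\Lambda(q)$. By (H4), $q_\nu\leq q$. We claim that $q_\nu\wedge r=0$ unless $\nu$ is a component of $\Lambda(r)$.

Suppose that it is not, and let $z=m(x_0,q_\nu(t),r(t))$. By Proposition \ref{prop:split}(1), $d_Y(x_0,z)$ is bounded independently of $t$. By (H4), the coefficients $d_V(x_0,z)$ with $V\not\subset Y$ are uniformly bounded. If $V\subsetneq Y$ and $d_V(x_0,z)>M$, then $\partial V$ lies in a fixed ball of $\C(Y)$. For a suitable $t_0$ and all $t\geq t_0$, the geodesic $[q_\nu(t_0),q_\nu(t)]_Y$ is far from this ball. So (H3) gives $d_V(x_0,z)\leq d_V(x_0,q_\nu(t_0))+O(1)$. By (H2), $z$ stays bounded, which proves the claim.

If $q\in I(r,r')$, then $q_\nu=q_\nu\wedge q=m(q_\nu\wedge r,\,q_\nu\wedge r',\,q_\nu)$. The two meets cannot both vanish, which gives the first statement. If $q$ is on the geodesic from $r$ to $r'$, then $q(t)$ is within $o(t)$ of $[r(t),r'(t)]$ by the $\CAT(0)$ inequality. So $q\in I(r,r')$ by Proposition \ref{prop:hull}. For (2), note that $q_\nu\wedge r_n\to q_\nu\neq0$.
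\end{proof}

\begin{lem}\label{lem:upper}
Let $\lambda\in\EL(S)$, $r\in\R(\lambda)$ and $t\geq1$. If $\pi_S(y)$ lies in a small enough neighborhood of $\lambda$, depending on $r$ and $t$, then $\Delta(r(t),y)=O(t^{1-\epsilon})$.
\end{lem}

\begin{proof}
We may assume that $r\neq0$. For $T\geq t$, the point $z=m(x_0,r(t),r(T))$ is within $O(t^{1-\epsilon})$ of $r(t)$. If $T$ is large and the neighborhood is small, then $[y,r(T)]_S$ is far from $[x_0,z]_S$. So $\pi_S(z)$ is close to $[x_0,y]_S$. By (H3), every proper domain $V$ with $d_V(x_0,z)>M$ has $d_V(y,r(T))\leq M$. Thus $z$ is between $x_0$ and $y$.
\end{proof}

Given finitely many rays in $\R(\lambda)$, we can therefore {\it represent} their positions at time $t$, up to $o(t)$, by ideals in a single model. The union of these ideals has $O(t)$ elements, so the rays have an upper bound in $\X$. Meets and joins are represented by intersections and unions. We obtain the following properties.
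\begin{enumerate}
\item[(L1)] $\R(\lambda)$ is a complete metric space and a distributive lattice with Lipschitz operations (Theorem \ref{thm:lattice} and Lemma \ref{lem:comp}).
\item[(L2)] Rescaling preserves meets and joins, and $sr\leq r$ for $s\leq1$ (Proposition \ref{prop:hull}).
\item[(L3)] Any finite join is the join of at most $\rho$ of its terms. This follows from \eqref{eq:breadth}, since the distance between two rays can be computed along any unbounded sequence of times.
\item[(L4)] The points $r\wedge r'$, $r$, $r\vee r'$, $r'$ are isometric to the consecutive vertices of a Euclidean rectangle (Lemma \ref{lem:box}(2)).
\end{enumerate}

\subsection{The cone of a lamination}
A {\it character} of $\R(\lambda)$ is a nonzero function $\phi:\R(\lambda)\to[0,\infty)$ which satisfies $\phi(sr)=s\phi(r)$ and takes meets and joins to minima and maxima.

\begin{thm}\label{thm:cone}
Let $\lambda\in\EL(S)$. Up to scaling, $\R(\lambda)$ has finitely many characters $\phi_1,\dots,\phi_k$, and $1\leq k\leq\rho$. For a unique choice of scalings, $\phi=(\phi_1,\dots,\phi_k)$ is an isometry and a lattice isomorphism onto a ratio cone $K(\lambda)\subset\RR^k$.
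\end{thm}

\begin{proof}
{\bf Characters separate points.}
Suppose that $r\not\leq r'$. For $s>1$ and $\delta>0$, let $\mathcal I$ be the lattice ideal generated by $sr'$ and the rays of speed at most $\delta$. By (L1) and (L3), any join of such rays has speed $O(\delta)$. The order relation is closed, so $r\notin\mathcal I$ when $s-1$ and $\delta$ are small. By the prime ideal theorem for distributive lattices, there is a prime filter $\mathcal F$ which contains $r$ and misses $\mathcal I$. Put
$$\phi(q)=\sup\big(\{0\}\cup\{a>0:\ a^{-1}q\in\mathcal F\}\big).$$
Then $\phi(q)\leq|q|/\delta$. By (L2) and primeness, $\phi$ is a character. It satisfies $\phi(r)\geq1>1/s\geq\phi(r')$.

\medskip\noindent{\bf The image is a convex cone.}
Let $\phi_1,\dots,\phi_k$ be pairwise non-proportional characters. Let $K\subset\RR^k$ be the image of $\phi=(\phi_1,\dots,\phi_k)$. If $k=1$, then $K=[0,\infty)$. Otherwise let $K_{ij}$ be the projection of $K$ to the coordinates $i\neq j$. Every vector whose slope is between the slopes of $u,v\in K_{ij}$ has the form $\max(au,bv)$. So $K_{ij}$ is a sector, and it has interior because $\phi_i$ and $\phi_j$ are not proportional.

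Suppose that $(w_i,w_j)\in K_{ij}$ for all $i\neq j$. Choose $v^{ij}\in K$ which agrees with $w$ in these two coordinates. Then $w=\max_i\min_jv^{ij}$ lies in $K$. (This is the lattice case of the Baker--Pixley theorem.) So $K$ is convex, and its closure has the form \eqref{eq:ratio}. For each pair $i\neq j$ take a point of $K$ which projects into $\inte K_{ij}$. The sum of these points is an interior point $w$ of $K$.

For small $\delta$, no term can be dropped from the join of the $k$ points obtained by adding $\delta$ to one coordinate of $w$. By (L3), $k\leq\rho$. We now take a maximal family of characters. It separates points, so $\phi$ is a lattice isomorphism onto $K$. Since $\R(\lambda)\neq\{0\}$, we have $k\geq1$.

\medskip\noindent{\bf The metric is Euclidean.}
Transfer the metric of $\R(\lambda)$ to $K$, and consider a box $\prod[w_i,(1+\delta)w_i]\subset\inte K$. By (L4), the distance between two points of the box which differ only in coordinate $i$ depends only on their two $i$th coordinates. Call it $d_i$. By (L4) again, $d^2=\sum d_i^2$ on the box.

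The diagonal $s\mapsto sw$ is a constant speed geodesic. In a product, the coordinates of such a path are constant speed geodesics. So $d_i(a,b)=\kappa_i|a-b|$ for some $\kappa_i>0$. The interiors of these boxes cover the connected set $\inte K$, so $\kappa_i$ does not depend on the box. Rescale $\phi_i$ so that $\kappa_i=1$.

Now $\phi^{-1}$ takes straight segments in $\inte K$ to local geodesics of $\R$, and these are geodesics because $\R$ is $\CAT(0)$. So $\phi^{-1}|_{\inte K}$ extends to an isometric embedding $\psi:\overline K\to\R(\lambda)$. By continuity, $\psi$ preserves meets and joins.

The map $\phi\psi$ preserves the order and fixes $\inte K$. A point of $\overline K$ with positive coordinates lies between interior points arbitrarily close to it, so it is fixed too. For any $w\in\overline K$, $u\in\inte K$ and $\delta>0$, we then have
$$\max(\phi\psi(w),\delta u)=\phi\psi(\max(w,\delta u))=\max(w,\delta u).$$
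Letting $\delta\to0$ gives $\phi\psi(w)=w$. So $K$ is closed and $\phi$ is an isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:cone} in each $Y_\nu$, and put $w_\nu(r)=\phi(r_\nu)$. Parts (1) and (2) follow from Proposition \ref{prop:split} and \eqref{eq:product}. By Lemma \ref{lem:comp}, a geodesic segment in $\R$ is covered by finitely many of the closed convex sets $\R(\Lambda)$. It is therefore a finite concatenation of segments in these sets, which gives (3).
\end{proof}

\subsection{Weights as speeds}

\begin{prop}\label{prop:speeds}
Let $\lambda\in\EL(S)$. Let $r\in\R(\lambda)$ have a weight $w$ with positive coordinates, and suppose that $\prod_{i=1}^k[w_i,(1+\delta)w_i]\subset K(\lambda)$ for some $\delta>0$. For each large $t$ there are a multi-curve $\sigma$ and a grouping $X_\sigma=X_1\times\dots\times X_k$ with the following property. The points $r(t)$ and $r((1+\delta)t)$ are within $o(t)$ of two points of $X_\sigma$ whose $X_i$-coordinates are at distance $\delta w_it+o(t)$.
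\end{prop}

\begin{proof}
Let $r^i$ be the ray whose weight is $w$ with the $i$th coordinate multiplied by $1+\delta$. Then $r^i\wedge r^j=r$ for $i\neq j$, and $\bigvee r^i=(1+\delta)r$. Represent $r(t)$ and $r^i(t)$ by ideals $A$ and $B_i$. After adding $o(t)$ elements to $A$, we may assume that it contains every $B_i\cap B_j$ with $i\neq j$. Apply Lemma \ref{lem:box}(2) to the blocks $U_i=B_i\setminus A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Suppose that $k\geq2$, and take $w\in\inte K(\lambda)$. Regard the $p_n$ as maximally noded surfaces in $X$. By Lemma \ref{lem:upper}, for any finite set of times the last proof can be carried out in the model of $(x_0,p_N)$, with $N$ large.

As $t\to\infty$, the largest coefficients of the independent blocks $U_1$ and $U_2$ tend to infinity. Up to $O(1)$, these coefficients are at most those of $(p_0,p_N)$, and hence at most those of $(p_0,\lambda)$. So (1) fails.

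Put $h(A)=d_S(\emptyset,A)$. There is a constant $C$ such that $h(B)>h(A)+C$ implies $S\in\supp(B\setminus A)$. In that case $A\setminus B$ has empty support, and so has bounded size. Let $A_j\subset A_j'$ be the bottom and the top of the box at time $t_j=(1+\delta/2)^j$. Their images are close to a common proper stratum, so $h(A_j')=h(A_j)+O(1)$. For large $j$ the set $A_j'\setminus A_{j+1}$ has size comparable to $t_j$, so $h(A_{j+1})\leq h(A_j')+C$. Hence $h(A_j)=O(j)$.

An ideal $B$ representing $p_n$ has $O(n)$ elements, so $A_j\setminus B$ is large for some $j=O(\log n)$. Then $h(B)\leq h(A_j)+C=O(\log n)$, and (2) fails.
\end{proof}

\section{Visibility}\label{sec:vis}

In this section we prove Theorem \ref{thm:vis}. Write $\Lambda^\pm=\Lambda(r^\pm)$. Since the curvature is negative, no flat strip or flat sector meets $\Teich(S)$. Uniqueness follows from the flat strip theorem.

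\medskip\noindent{\bf The conditions are necessary.}
Let $g$ be a line in $\Teich(S)$ with ends $r^\pm$. If a curve $\alpha$ crosses neither lamination, then by \eqref{eq:cross} the convex function $d(g(t),X_\alpha)$ is bounded, and hence constant. Then $g$ and its projection to $X_\alpha$ bound a flat strip, which is impossible. This also excludes a common component $\nu$ with $Y_\nu\neq S$. A common component filling $S$ would put both rays in one orthant, whereas their Tits angle is $\pi$. So (1) holds.

Suppose that (2) fails for $A$ and $B$. Let $r_A$ and $r_B$ be the parts of $r^+$ and $r^-$ on $A$ and $B$, rescaled to unit speed. By \eqref{eq:product}, the path through $r^+,r_A,r_B,r^-$ in the Tits boundary has length
$$\arccos\sqrt{E_{r^+}(A)}+\frac\pi2+\arccos\sqrt{E_{r^-}(B)}\leq\pi.$$
Its midpoint $q$ has Tits angle at most $\pi/2$ with each of $r^\pm$. Seen from a point of $g$, these two angles add up to $\pi$. So they are equal to the Tits angles, and we obtain a flat sector \cite[II.9.9]{BH}. This is a contradiction.

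\medskip\noindent{\bf The conditions are sufficient.}
Assume (1) and (2).

\begin{claim}\label{claim:tits}
The infimum of the lengths of paths from $r^+$ to $r^-$ in the Tits boundary is greater than $\pi$.
\end{claim}

Let $\nu_i$, $i\in I$, be the components of $\Lambda^+$, with energies $a_i$. Let $\nu_j$, $j\in J$, be those of $\Lambda^-$, with energies $b_j$. Join $i$ to $j$ by an edge when $\nu_i$ crosses $\nu_j$. Condition (2) implies that every vertex has a neighbor. It also implies that every nonempty proper subset of $I$ has strictly smaller energy than its set of neighbors.

Put a small positive number on each edge and subtract it from the energies of both ends. The strict inequalities persist, so the weighted form of Hall's marriage theorem applies to what remains. We obtain numbers $p_{ij}>0$ on the edges with
$$\sum_jp_{ij}=a_i,\qquad\sum_ip_{ij}=b_j.$$
The graph is connected, since the two sides of any component have equal energy.

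For $q\in\R$ put $x_i=|q_{\nu_i}|/\sqrt{a_i}$ and $y_j=|q_{\nu_j}|/\sqrt{b_j}$. Among the other components of $\Lambda(q)$, let $z_+^2$ be the energy of those disjoint from $\Lambda^+$, and let $z_-^2$ be the energy of the rest, with $z_\pm\geq0$. Define
$$F(q)=\Big(\big(\sqrt{p_{ij}}\,(x_i-y_j)\big)_{ij},\ z_+,\ z_-\Big).$$
On each $\R(\Lambda)$ and for each edge, one of $x_i$ and $y_j$ vanishes identically. So $F$ preserves norms and is $1$-Lipschitz on each $\R(\Lambda)$. By Theorem \ref{thm:main}(3) it is $1$-Lipschitz on $\R$. It maps $r^\pm$ to $\pm e$, where $e=((\sqrt{p_{ij}})_{ij},0,0)$.

If $F(q)$ is near $e$, then all $x_i$ are positive, so all $y_j$ vanish and $z_-=0$. Thus $F(q)$ lies in the linear space $V_+$ of vectors $((\sqrt{p_{ij}}\,x_i)_{ij},z,0)$. If $F(q)$ is near $-e$, then all $y_j$ are positive and all $x_i$ vanish. Also $z_+=0$, since by (1) no domain is disjoint from both laminations. Thus $F(q)$ lies in the linear space $V_-$ of vectors $((\sqrt{p_{ij}}\,y_j)_{ij},0,z)$. Since the graph is connected, $V_+\cap V_-=\RR e$.

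If the claim fails, $F$ gives paths from $e$ to $-e$ in the unit sphere whose lengths tend to $\pi$. A subsequence converges to half of a great circle. This arc begins in $V_+$ and ends in $V_-$, so the plane it spans lies in $V_+\cap V_-$. This contradiction proves the claim.

\medskip
Let $f$ be the sum of the Busemann functions of $r^+$ and $r^-$. Each nonempty sublevel set of $f$ is closed and convex, and has both $r^+$ and $r^-$ in its boundary. By Claim \ref{claim:tits} and Theorem \ref{thm:CL}, $f$ attains its minimum at some $x\in X$.

Let $\beta$ be the angle at $x$ between the rays asymptotic to $r^+$ and $r^-$. By the first variation formula, the derivative of $f$ toward $r^+$ is at most $-1-\cos\beta$. So $\beta=\pi$, and the two rays form a line. If the line met some $X_\alpha$, it would lie in $X_\alpha$ by non-refraction. This would contradict (1) and \eqref{eq:cross}. So the line lies in $\Teich(S)$. \qed

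\section{Laminations with prescribed cones}\label{sec:real}

We now prove Theorem \ref{thm:real}. As in \cite[\S7]{Mo1} and \cite{CLM}, we compose large powers of partial pseudo-Anosov maps. The rays will move in $k$ disjoint tori at once. From time to time one torus is replaced by another. The replacements must occur in a fixed order, and this imposes the inequalities \eqref{eq:ratio}.

\subsection{A sequence of flats}
Choose disjoint one holed tori $Y_1,\dots,Y_k$. By the assumption on $S$, their boundary curves are distinct and essential. Let $W_i$ be the complement of the tori other than $Y_i$. Choose mapping classes $f_i$ supported on $Y_i$ and pseudo-Anosov there, with a common translation length $\tau$. Their axes span a flat $F:\RR^k\to X$ in the stratum of $\bigcup\partial Y_i$. The map $f_i$ translates the $i$th coordinate by $\tau$. Choose $h_i$ supported on $W_i$ with $d_{W_i}(\partial Y_i,h_i\partial Y_i)\geq10$.

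Apply Theorem \ref{thm:vis} in $W_i$ to the negative half of the axis of $f_i$ and the $h_i$-image of its positive half. These rays are joined by a line. It follows that the map which equals $F$ where the $i$th coordinate is negative, and $h_iF$ elsewhere, is within bounded distance of an isometric embedding of $\RR^k$.

Choose indices $i_n$ and positive multiples $s_n$ of $\tau$ as follows.
\begin{itemize}
\item The pairs $(i_{2l-1},i_{2l})$ run periodically through all ordered pairs of distinct indices.
\item Along those $l$ for which the pair is $(i,j)$, we have $s_{2l-1}/s_{2l}\to c_{ij}$.
\item $\min(s_{2l+1},s_{2l+2})\geq(l+1)\max(s_{2l-1},s_{2l})$.
\end{itemize}
Let $v_0=0\in\RR^k$, and obtain $v_n$ from $v_{n-1}$ by raising its $i_n$th coordinate to $s_n$. Write the increase as $e_n\tau$. Put
$$g_n=f_{i_1}^{e_1}h_{i_1}\cdots f_{i_n}^{e_n}h_{i_n},\qquad F_n(v)=g_nF(v-v_n).$$
With $g=g_{n-1}f_{i_n}^{e_n}$, we have $F_{n-1}(v)=gF(v-v_n)$ and $F_n(v)=gh_{i_n}F(v-v_n)$. So the map which equals $F_{n-1}$ where the $i_n$th coordinate is less than $s_n$, and $F_n$ elsewhere, is within $O(1)$ of an isometric embedding.

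We call $g_nY_1,\dots,g_nY_k$ the {\it tori of $F_n$}. Since $Y_i$ and $h_iY_i$ fill $W_i$, we have the following.
\begin{enumerate}
\item[($*$)] A curve which cuts no torus of $F_{n-1}$ or $F_n$ is one of the $k-1$ curves $g_n\partial Y_j$ with $j\neq i_n$.
\end{enumerate}

\subsection{The rays}
Let $w\in\inte K$ and put $t_n=s_n/w_{i_n}$. Then $t_{2l+1}/t_{2l}\to\infty$. Along each pair $(i,j)$, the ratio $t_{2l}/t_{2l-1}$ tends to $w_i/(c_{ij}w_j)\in(1,\infty]$. So from some index $a$ on, the times $t_n$ increase at least geometrically. Define
$$\gamma_w(t)=F_n(tw)\qquad\text{for }t_n\leq t<t_{n+1}.$$
On each interval $[t_{n-1},t_{n+1}]$, this path is within $O(1)$ of a geodesic of speed $|w|$.

\begin{lem}
There is a ray $r_w$ with $d(r_w(t),\gamma_w(t))=O(\log t)$.
\end{lem}

\begin{proof}
Let $c_N:[t_a,t_N]\to X$ be the geodesic with the same end points as $\gamma_w$, and let $D(t)=d(\gamma_w(t),c_N(t))$. On $[t_{n-1},t_{n+1}]$ the function $D$ is within $O(1)$ of a convex function. So its difference quotients $d_n$ on the intervals $[t_n,t_{n+1}]$ satisfy $d_{n-1}\leq d_n+O(1/t_n)$. Since $d_{N-1}\leq0$, we get $d_n\leq O(1/t_{n+1})$. Hence $D(t)=O(\log t)$, uniformly in $N$. As in the proof of Theorem \ref{thm:lattice}, the $c_N$ converge to the desired ray.
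\end{proof}

Choose times $T_l$ such that $T_l/\max(s_{2l-1},s_{2l})$ and $\min(s_{2l+1},s_{2l+2})/T_l$ tend to infinity. For each $w$ and all large $l$ we have $\gamma_w(T_l)=F_{2l}(T_lw)$. So $w\mapsto r_w$ is an isometric embedding of $\inte K$ in $\R$, and it commutes with rescaling.

A {\it window} around $t_n$ is an interval $[t^-,t^+]$ whose end points are on either side of $t_n$, at distances comparable to $t_n$, and which contains no other $t_m$. We define windows around a pair $t_{2l-1},t_{2l}$ in the same way. For a one holed torus $Z$, (H4) shows that $\pi_Z$ is coarsely constant on $F_m$ unless $Z$ is a torus of $F_m$. In that case it is a quasi-isometric embedding of one coordinate. We conclude the following.
\begin{enumerate}
\item[($**$)] If $Z$ is a torus of a flat used during a window, then $d_Z(r_w(t^-),r_w(t^+))$ is comparable to $t^+$.
\end{enumerate}

Suppose that $r_w$ stays a bounded distance from some $X_\alpha$. By ($**$) and (H4), $\alpha$ cuts no torus of $F_n$ for large $n$. By ($*$), $\alpha=g_n\partial Y_j$ for some $j$. But then $\alpha$ cuts $g_mY_j$, where $m>n$ is the next index with $i_m=j$. This contradiction shows that $\Lambda(r_w)$ is minimal and filling. By Lemma \ref{lem:comp}(2) it does not depend on $w$. Call it $\lambda$.

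\subsection{Computing the cone}
We show that $K(\lambda)=K$ in three steps.

\medskip\noindent{\bf The weight of $r_w$ has positive coordinates.}
Suppose that it does not. Let $q$ be the join of $r_w$ with a ray whose weight has very small positive coordinates. Then $q\neq r_w$, and $q\wedge(1+\delta)r_w=r_w$ for every $\delta>0$. For small $\delta$ there are windows $[t,(1+\delta)t]$ around all large $t_n$. Represent $q(t)$ and $r_w((1+\delta)t)$ by ideals $A$ and $B$, so that $A\cap B$ represents $r_w(t)$.

By ($**$), the support of $B\setminus A$ contains all tori of $F_{n-1}$ and $F_n$. The block $A\setminus B$ has size comparable to $t$, so its support contains a domain. By Lemma \ref{lem:box}(1) this domain is disjoint from all these tori. This contradicts ($*$).

\medskip\noindent{\bf The weight of $r_w$ is $w$.}
By (H2) and (H4), the points between $F_n(v)$ and $F_n(v')$ are, up to $O(1)$, the images of the points of the coordinate box spanned by $v$ and $v'$. Apply this at the times $T_l$. For small $\delta$ we find that
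$$I\big((1-\delta)r_w,(1+\delta)r_w\big)=\Big\{r_u:\ u\in\prod_i[(1-\delta)w_i,(1+\delta)w_i]\Big\}.$$
By the first step, the left side is a neighborhood of $r_w$ in $\R(\lambda)$. So $k(\lambda)=k$, and $\phi(r_w)$ is an interior point of $K(\lambda)$. For small $\delta$, the linear isometry $u\mapsto\phi(r_u)$ therefore takes a coordinate box onto a coordinate box. It takes $w$ to a positive vector, so it is a permutation of the coordinates. After renumbering we have $\phi(r_w)=w$, and $K\subset K(\lambda)$.

\medskip\noindent{\bf There are no other rays.}
If $K\neq K(\lambda)$, some point $u\in\partial K$ is interior to $K(\lambda)$. Its coordinates are positive, and $u_i=c_{ij}u_j$ for some $i\neq j$. Choose $\delta\in(0,1)$, and then $w\in\inte K$ near $u$, such that
$$\prod_l[w_l,(1+\delta)w_l]\subset K(\lambda),\qquad w_i<(1+\delta/3)\,c_{ij}w_j.$$
For infinitely many odd $n$ we have $t_n<t_{n+1}<(1+\delta/3)t_n$. With $t=t_n/(1+\delta/3)$, the interval $[t,(1+\delta)t]$ is then a window around $t_n$ and $t_{n+1}$.

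Let $\sigma$ be the multi-curve given by Proposition \ref{prop:speeds}. Its complement has at least $k$ components. By ($**$) and (H4), it cuts no torus of $F_{n-1}$, $F_n$ or $F_{n+1}$. Applying ($*$) to $n$ and to $n+1$, we see that $\sigma$ consists of curves $g_n\partial Y_l$ with $l\neq i,j$. So its complement has at most $k-1$ components. This contradiction completes the proof of Theorem \ref{thm:real}. \qed

\begin{thebibliography}{BKMM}

\bibitem[Ban]{Ban} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988).

\bibitem[Beh]{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BHS19]{BHS2} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

\bibitem[BHS21]{BHS3} J. Behrstock, M. Hagen and A. Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).

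\bibitem[BKMM]{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[BeM]{BeM} J. Behrstock and Y. Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Br]{Br} J. Brock, \emph{The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BrM]{BrM} J. Brock and H. Masur, \emph{Coarse and synthetic Weil-Petersson geometry: quasi-flats, geodesics, and relative hyperbolicity}, Geom. Topol. 12 (2008).

\bibitem[BMM]{BMM} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. 19 (2010).

\bibitem[CL]{CL} P.-E. Caprace and A. Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. 346 (2010).

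\bibitem[CLM]{CLM} M. Clay, C. Leininger and J. Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil-Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem[FFH]{FFH} T. Fern\'os, D. Futer and M. Hagen, \emph{Homotopy equivalent boundaries of cube complexes}, arXiv:2303.06932.

\bibitem[Ham]{Ham} U. Hamenst\"adt, \emph{Train tracks and the Gromov boundary of the complex of curves}, in Spaces of Kleinian groups, Cambridge Univ. Press, 2006.

\bibitem[Kla]{Kla} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).

\bibitem[Mas]{Mas} H. Masur, \emph{The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

\bibitem[MM99]{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

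\bibitem[MM00]{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[MiM]{MiM} Y. Minsky and B. Modami, \emph{Bottlenecks for Weil-Petersson geodesics}, arXiv:2001.11476.

\bibitem[Mo12]{Mo1} B. Modami, \emph{Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces}, arXiv:1212.0051.

\bibitem[Mo14]{Mo2} B. Modami, \emph{Asymptotics of a class of Weil-Petersson geodesics and divergence of Weil-Petersson geodesics}, arXiv:1401.3234.

\bibitem[OP]{OP} M. Owen and J. S. Provan, \emph{A fast algorithm for computing geodesic distances in tree space}, IEEE/ACM Trans. Comput. Biol. Bioinform. 8 (2011).

\bibitem[W03]{W1} S. Wolpert, \emph{Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry 8 (2003).

\bibitem[W08]{W2} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008).

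\end{thebibliography}

\end{document}
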